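\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\X}{\mathcal X}
\newcommand{\fin}{f_{\rm in}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\allowdisplaybreaks

\begin{document}
\title[Global convergence for the Kuramoto equation]{Global convergence for the reflection-symmetric Kuramoto equation with Gaussian frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we study the mean-field Kuramoto equation when the law of the natural frequencies is a Gaussian, or any scale mixture of centered Gaussians. We prove that every reflection-symmetric solution with integrable initial data converges to a stationary state, whatever the coupling strength. Above the critical coupling, the limit is Kuramoto's partially locked state for an open and dense set of such data. The main new point is a dissipation inequality valid for an arbitrary real driving field. It is obtained by comparing the Ott--Antonsen Riccati equation with an auxiliary Schr\"odinger operator.
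\end{abstract}

\section{Introduction}

In this paper, we study the long-time behavior of the Kuramoto equation in $\T\times\R\times(0,\infty)$, with $\T=\R/2\pi\mathbb Z$:
\begin{equation}\label{kur}
\left\{
\begin{array}{l}
\partial_tf+\partial_\theta\big[\big(\omega+K\Im(re^{-i\theta})\big)f\big]=0,\\[1mm]
r(t)=\displaystyle\iint e^{i\theta}f(t,\theta,\omega)\,d\theta\,d\omega,
\end{array}
\right.
\end{equation}
with the initial condition
$$f\big|_{t=0}=\fin.$$
Here $f$ is the probability density of oscillators with phase $\theta$ and natural frequency $\omega$, $K>0$ is the coupling strength, and $r$ is the order parameter. The frequency law $g(\omega)=\int f\,d\theta$ does not depend on time.

When all the frequencies are equal, \eqref{kur} reduces to a gradient flow, whose global dynamics is well understood; see \cite{BCM15} and, for finite populations, \cite{BMPRS,KL}. For distributed frequencies the corresponding potential \cite{vHW} is unbounded along drifting oscillators, and it does not yield convergence.

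The model was introduced by Kuramoto \cite{Ku}, who found its basic stationary states. Let $g$ be even and strictly decreasing on $(0,\infty)$. For $a\in\R\setminus\{0\}$, let $f_a$ be the following probability measure with frequency law $g$: the oscillators with $|\omega|\le|a|$ rest at the stable zero of $\omega-a\sin\theta$, and the others have a phase density proportional to $|\omega-a\sin\theta|^{-1}$. Let $f_0=g/2\pi$ be the incoherent state. The order parameter of $f_a$ is
\begin{equation}\label{Ra}
R_a=a\int_{-1}^1g(as)\sqrt{1-s^2}\,ds,\qquad R_0=0,
\end{equation}
and $f_a$ is stationary exactly when
\begin{equation}\label{sc}
a=KR_a .
\end{equation}
Put $K_c=2/(\pi g(0))$. For $K\le K_c$ the only solution of \eqref{sc} is $a=0$. For $K>K_c$ there are two more, $a=\pm Kr_*$ with $r_*>0$, and $f_{\pm Kr_*}$ are called the partially locked states. We recall briefly what is known about the stability of these states.

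The linear theory is due to Strogatz and Mirollo \cite{SM,MS}. The local nonlinear stability of $f_0$ for $K<K_c$ was proved by Chiba \cite{Ch}, Dietert \cite{D16}, and Fernandez, G\'erard-Varet and Giacomin \cite{FGG}; the first two papers also describe the bifurcation at $K_c$. For $K>K_c$, Dietert, Fernandez and G\'erard-Varet \cite{DFG} proved the local stability of the partially locked states for analytic $g$, and Dietert \cite{D17} extended this to Sobolev regularity. Less is known for large data. Dietert \cite{D16} showed that $r\in L^2(0,\infty)$ for square integrable data if $K\int_0^\infty|\hat g|<2$, where $\hat g(u)=\int ge^{i\omega u}d\omega$. For the Gaussian this is the whole range $K<K_c$. Phase concentration and convergence for compactly supported $g$ and large $K$ were obtained in \cite{CCHKK,HKMP,MP}. Finally, Ott and Antonsen \cite{OA08,OA09} reduced the long-time dynamics to an ordinary differential equation when $g$ is rational, and solved it for the Cauchy law. The Gaussian law has no finite-dimensional reduction of this kind.

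It is expected that for $K>K_c$ every solution either converges to $f_0$, which should be exceptional, or satisfies $|r(t)|\to r_*$; see Strogatz \cite{St}, who raised the problem of global stability, and the survey \cite[Section 1]{DF}. To our knowledge this has been open for the Gaussian law at every $K>K_c$, even for symmetric data. Here we prove it for all reflection-symmetric data.

Assume that, for some probability measure $\mu$ on $(0,\infty)$,
\begin{equation}\label{mix}
g(\omega)=\int_0^\infty g_\tau(\omega)\,d\mu(\tau),\qquad g_\tau(\omega)=\sqrt{\tau/\pi}\,e^{-\tau\omega^2}.
\end{equation}
Besides the Gaussian, this class contains the Cauchy, Student, Laplace and logistic laws \cite{AM}. We allow $g(0)=\infty$, in which case $K_c=0$. Let
$$\X=\Big\{f\in L^1(\T\times\R):\ f\ge0,\ \int f\,d\theta=g,\ f(-\theta,-\omega)=f(\theta,\omega)\Big\},$$
with the $L^1$ distance. By rotation invariance, the choice of the axis $\theta=0$ is immaterial. By a solution of \eqref{kur} we mean the image of $\fin$ under the characteristic flow. It exists for all $t\in\R$ and is unique \cite{La}, \cite[Section 2]{D16}. By uniqueness, if $\fin\in\X$, then $f(t)\in\X$ and $r(t)$ is real.

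Our main result is the following.

\begin{Thm}\label{main}
Assume \eqref{mix} and let $K>0$.
\begin{itemize}
\item[(i)] For every $\fin\in\X$ there is a solution $a$ of \eqref{sc} such that
$$Kr(t)\to a\quad\text{and}\quad f(t)\to f_a\ \text{weakly},\qquad t\to\infty .$$
\item[(ii)] If $K>K_c$, the set of $\fin\in\X$ for which $|r(t)|\to r_*$ is open and dense in $\X$.
\end{itemize}
\end{Thm}

\begin{Rem}
The new range is $K>K_c$. In contrast with \cite{Ch,D16,DFG,D17}, the data need not be smooth or close to a stationary state. In contrast with \cite{CCHKK,HKMP,MP}, the coupling need not be large. The exceptional set in {\rm(ii)} is not empty, since it contains $f_0$. Some assumption on the shape of $g$ is necessary, because even bimodal laws can produce symmetric standing waves \cite{Ma}.
\end{Rem}

\begin{Rem}\label{line}
The proof of {\rm(i)} applies to any density $\fin$ with frequency law $g$ for which $\Im r(t)\to0$. Thus $r(t)$ converges as soon as it approaches a line through the origin. We do not prove that this happens for all non-symmetric data, and we do not treat unimodal laws outside the class \eqref{mix}, such as the uniform law. These two parts of the conjecture are not settled here.
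\end{Rem}

\begin{Rem}
Our new observation is that the work done on the oscillators by a real field $q(t)$ is the derivative of a bounded quantity plus a nonnegative term, whatever $q$ is. The sign comes from comparing the three operators
$$-4\partial_t^2+q^2+2\dot q,\qquad -4\partial_t^2+q^2-2\dot q,\qquad -4\partial_t^2+q^2 .$$
In the Feynman--Kac formula this comparison becomes $\cosh\ge1$. Several ingredients are classical: the Riccati description of the phases \cite{WS,OA08}, the Darboux pair $q^2\pm2\dot q$ \cite{De}, and the probabilistic representation of Weyl functions \cite{JPY}. The use of $\dot q$ as a multiplier goes back to Popov \cite{Po} and Levin \cite{Le}.
\end{Rem}

More precisely, Theorem \ref{main} follows from an a priori inequality for oscillators driven by a prescribed field. Let $\Q$ be the set of measurable $q:\R\to\C$ with $|q|\le K$. If $\dot\theta=\omega+\Im(qe^{-i\theta})$, then $z=e^{i\theta}$ solves
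\begin{equation}\label{ric}
\dot z=-pz+\tfrac12\big(q-\bar qz^2\big)
\end{equation}
with $p=-i\omega$. For $\Re p>0$, equation \eqref{ric} has a unique solution $z(t,p)$ on $\R$ with $\sup_t|z|<1$, and it is holomorphic in $p$ (Proposition \ref{flow}). Using its boundary values, we define the response to $q$ by
$$R_q(t)=\int g(\omega)\,z(t,-i\omega)\,d\omega .$$
For $q\equiv a\in\R$ we have $z=z_a:=a/(p+\sqrt{p^2+a^2})$. The $l$-th phase moment of $f_a$ at frequency $\omega$ is $z_a(-i\omega)^l$, so this notation agrees with \eqref{Ra}.

\begin{Thm}\label{main2}
Assume \eqref{mix}. To every real $q\in\Q$ one can associate a real function $S_q(t)$, which depends only on the restriction of $q(t+\cdot)$ to $(-\infty,0)$, with the following properties.
\begin{itemize}
\item[(a)] $|S_q|\le CK$ with an absolute constant $C$. If $q_n\to q$ a.e., then $S_{q_n}(t)\to S_q(t)$.
\item[(b)] If $q\equiv a$, then $S_a=aR_a-\int_0^aR_b\,db$.
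\item[(c)] If $q\in C^1(\R)$ and $\dot q$ is bounded, then $S_q,R_q\in C^1(\R)$ and
\begin{equation}\label{diss}
\dot S_q(t)\le q(t)\dot R_q(t),\qquad t\in\R .
\end{equation}
If equality holds at a time $t$ with $q(t)\ne0$, then $q$ is constant on $(-\infty,t]$.
\end{itemize}
\end{Thm}

The paper is arranged as follows. In Section 2 we deduce Theorem \ref{main} from Theorem \ref{main2}. In Section 3 we introduce the auxiliary function and prove Theorem \ref{main2} by means of a differential identity and a comparison principle. These are established in Sections 4 and 5. The appendix contains the facts about the driven flow that are used throughout.

\section{Proof of Theorem \ref{main}}

In this section we take Theorem \ref{main2} for granted. We also use Propositions \ref{flow}--\ref{homeo} of the appendix. For real $q\in\Q$ set
$$E_q(t)=S_q(t)-\frac K2R_q(t)^2 .$$
This function is bounded, and $E_{q_n}(t)\to E_q(t)$ if $q_n\to q$ a.e. It is continuous in $t$, because translations are continuous in $L^1_{loc}$. We call the numbers $E_a$, where $a$ solves \eqref{sc}, the critical values. We have $E_0=0$. If $K>K_c$, then $R_b>b/K$ for $0<b<Kr_*$, and Theorem \ref{main2}(b) gives
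\begin{equation}\label{Estar}
E_*:=E_{\pm Kr_*}=\int_0^{Kr_*}\Big(\frac bK-R_b\Big)db<0 .
\end{equation}

A real $q\in\Q$ with $q=KR_q$ on $\R$ will be called a complete solution. The functions $R_q$, $q\in\Q$, are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem we therefore have the following compactness property.
\begin{itemize}
\item[(C)] If $q_n\in\Q$ and $q_n-KR_{q_n}\to0$ locally uniformly, then a subsequence converges locally uniformly to some $q$ with $q=KR_q$. If the $q_n$ are real, then $q$ is a complete solution, and along this subsequence $E_{q_n}(t_n)\to E_q(t)$ whenever $t_n\to t$.
\end{itemize}

\begin{Lem}\label{lyap}
If $q$ is a complete solution, then $E_q$ is nonincreasing. If $E_q$ is constant on $(t_0,\infty)$, where $t_0\ge-\infty$, then on that interval $q$ equals a solution $a$ of \eqref{sc} and $E_q=E_a$.
\end{Lem}

\begin{proof}
By Proposition \ref{flow}, $q=KR_q$ is Lipschitz, and hence $C^1$ with bounded derivative. So $\dot E_q=\dot S_q-q\dot R_q\le0$. Suppose that $\dot E_q=0$ on $(t_0,\infty)$. For every $t>t_0$ with $q(t)\ne0$, the function $q$ is constant on $(-\infty,t]$. By continuity, either $q=0$ on $(t_0,\infty)$ or $q$ is constant on $\R$. In both cases $q$ equals a constant $a$ on $(t_0,\infty)$. Then $q(t+\cdot)\to a$ as $t\to\infty$, which gives $a=KR_a$ and $E_q=E_a$ on $(t_0,\infty)$.
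\end{proof}

The next lemma is a standard device for asymptotically autonomous systems; compare \cite{MST}.

\begin{Lem}\label{cross}
Let $c<c'$, where $c$ is not a critical value. There is $N\ge1$ with the following property. If $q\in\Q$ is real, $|q-KR_q|\le1/N$ on $[s-N,\infty)$, and $E_q(s)\le c$, then $E_q<c'$ on $[s,\infty)$.
\end{Lem}

\begin{proof}
Suppose not. After translations in time we find real $q_n\in\Q$ and $\ell_n>0$ such that $|q_n-KR_{q_n}|\le1/n$ on $[-n,\infty)$ and
$$E_{q_n}(0)=c,\qquad E_{q_n}\ge c\ \text{ on }[0,\ell_n],\qquad E_{q_n}(\ell_n)=c' .$$
By (C) we may assume that $q_n$ tends to a complete solution $q$ and that $\ell_n\to\ell\in[0,\infty]$. If $\ell<\infty$, then $E_q(\ell)=c'>E_q(0)$, which contradicts Lemma \ref{lyap}. If $\ell=\infty$, then $E_q=c$ on $[0,\infty)$, so $c$ is a critical value. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
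Let $q=Kr\mathbf 1_{t\ge0}$, and let $\Phi_{s,t}(\zeta;p)$ be the flow of \eqref{ric}. Since $q=0$ for $t<0$, we have $z(t,p)=\Phi_{0,t}(0;p)$ for $t\ge0$. Thus
\begin{equation}\label{err}
r(t)-R_q(t)=\iint\fin\big[\Phi_{0,t}(e^{i\theta};-i\omega)-\Phi_{0,t}(0;-i\omega)\big]\,d\theta\,d\omega .
\end{equation}
By Proposition \ref{memory}, the modulus of the right side is at most some $\epsilon(t)\to0$. The function $\epsilon$ depends on $\fin$, but not on the field in $\Q$ that defines $\Phi$.

\medskip
\noindent{\bf Step I: Convergence.} We only assume $\Im r(t)\to0$, as in Remark \ref{line}. Put $q^\circ=\Re q$. By \eqref{err} and (C), every sequence $t_n\to\infty$ has a subsequence along which $q(t_n+\cdot)$ converges locally uniformly. The limit is a complete solution, and it is also the limit of $q^\circ(t_n+\cdot)$. Hence $q^\circ-KR_{q^\circ}\to0$ as $t\to\infty$.

If $\liminf E_{q^\circ}<\limsup E_{q^\circ}$, we can choose $c<c'$ strictly between these numbers, with $c$ not critical. This contradicts Lemma \ref{cross}. So $E_{q^\circ}(t)$ converges, and $E$ is constant along every limit of translates of $q$. By Lemma \ref{lyap}, every such limit is a constant solution of \eqref{sc}. There are at most three of these, and $q$ is continuous on $[0,\infty)$. Therefore $q(t)$ tends to one of them, say $a$.

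It follows that $z(t,p)\to z_a(p)$ for $\Re p>0$. These holomorphic functions are bounded by $1$. So, for each $l\ge1$, the boundary values of $z(t,\cdot)^l$ tend to those of $z_a^l$ weakly-$*$ in $L^\infty(\R)$. For $\varphi\in L^\infty(\R)$, Proposition \ref{memory} with $F=\varphi\fin$ now gives
$$\iint\varphi(\omega)e^{il\theta}f(t)\,d\theta\,d\omega=\int\varphi g\,z(t,-i\omega)^l\,d\omega+o(1)\longrightarrow\int\varphi g\,z_a(-i\omega)^l\,d\omega .$$
The frequency law is fixed, so this proves that $f(t)\to f_a$ weakly.

\medskip
\noindent{\bf Step II: Openness.} Let $K>K_c$, $\fin\in\X$ and $|r(t)|\to r_*$. Fix $E_*<c<c'<0$ and take $N$ from Lemma \ref{cross}. Choose $T>N$ such that $E_q(T)<c$ and $K\epsilon(t)\le1/(2N)$ for $t\ge T-N$. Let $\tilde f_{\rm in}\in\X$ generate the field $\tilde q$. By \eqref{err},
$$|\tilde q(t)-KR_{\tilde q}(t)|\le K\epsilon(t)+2K\|\tilde f_{\rm in}-\fin\|_{L^1},\qquad t\ge0 .$$
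If $\tilde f_{\rm in}$ is close enough to $\fin$, this is at most $1/N$ on $[T-N,\infty)$, and $E_{\tilde q}(T)\le c$ by Proposition \ref{homeo}. Hence $E_{\tilde q}<c'<0$ on $[T,\infty)$. So $\tilde q$ does not tend to $0$, and Step I gives $|\tilde q(t)|\to Kr_*$.

\medskip
\noindent{\bf Step III: Density.} Let $K>K_c$, and let $\mathcal Z$ be the set of data in $\X$ for which $r(t)\to0$. Fix $\fin\in\mathcal Z$ and put $f^\sharp=(1+\cos\theta)f_0\in\X$. We claim that there is $T>0$ such that
\begin{equation}\label{claim}
(1-\delta)f(T)+\delta f^\sharp\notin\mathcal Z\qquad\text{for all small }\delta>0 .
\end{equation}
Solving \eqref{kur} backward for a time $T$ and using Proposition \ref{homeo}, we then obtain data in $\X\setminus\mathcal Z$ that converge to $\fin$. This proves density.

If the claim fails, there are $T_n\to\infty$ and $\delta_n\to0^+$ such that the data $(1-\delta_n)f(T_n)+\delta_nf^\sharp$ belong to $\mathcal Z$. Let $r_n(t)$, $t\ge0$, be the corresponding order parameters.

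{\bf III.1: The perturbed solutions stay small.} Set $q_n(t)=q(T_n+t)$ for $t<0$ and $q_n(t)=Kr_n(t)$ for $t\ge0$. Formula \eqref{err}, applied with the field $q_n(\cdot-T_n)$, gives
$$|q_n(t)-KR_{q_n}(t)|\le K\epsilon(T_n+t)+2K\delta_n,\qquad t\ge-T_n .$$
Moreover, $E_{q_n}(0)=E_q(T_n)\to0$, and $E_{q_n}(t)\to0$ as $t\to\infty$ for each $n$. For small $c>0$, apply Lemma \ref{cross} to the pairs $(c,2c)$ and $(-2c,-c)$. It shows that $|E_{q_n}|<2c$ on $[0,\infty)$ for large $n$. Hence any limit of translates $q_n(t_n+\cdot)$ with $t_n\ge0$ is a complete solution with $E=0$ on $[0,\infty)$. By Lemma \ref{lyap} and \eqref{Estar}, it vanishes on $[0,\infty)$. In view of (C), this proves
\begin{equation}\label{small}
\beta_n:=K\sup_{t\ge0}|r_n(t)|\to0 .
\end{equation}

{\bf III.2: The linear instability.} Let $\Theta_{s,t}(\theta,\omega)$ be the flow of $\dot\theta=\omega-Kr_n\sin\theta$, and put
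$$v_n(t)=\big(r_n(t)-r(T_n+t)\big)/\delta_n,\qquad t\ge0 .$$
Differentiate $\iint\cos\Theta_{s,t}\,f(T_n+s)$ with respect to $s$ and integrate over $(0,t)$. This gives
$$v_n(t)=F_n(t)+\int_0^tk_n(t,s)v_n(s)\,ds,$$
where
\begin{align*}
F_n(t)&=\iint\cos\Theta_{0,t}\,\big(f^\sharp-f(T_n)\big)\,d\theta\,d\omega,\\
k_n(t,s)&=K\iint\sin\theta\,\sin\Theta_{s,t}\,\partial_\theta\Theta_{s,t}\,f(T_n+s)\,d\theta\,d\omega .
\end{align*}
We have $|F_n|\le2$ and $|k_n(t,s)|\le Ke^{\beta_n(t-s)}$. For fixed $u\ge0$, \eqref{small} implies that $\Theta_{s,s+u}-\theta-\omega u\to0$ and $\partial_\theta\Theta_{s,s+u}\to1$, uniformly in $(s,\theta,\omega)$. Also $f(t)\to f_0$ weakly, by Step I. Therefore
$$F_n(u)\to\tfrac12\hat g(u),\qquad \gamma_n(u):=\sup_{s\ge0}\big|k_n(s+u,s)-\tfrac K2\hat g(u)\big|\to0 .$$
With convolutions taken on $(0,\infty)$, we can write
\begin{equation}\label{volt}
v_n-\tfrac K2\,\hat g*v_n=F_n+b_n,\qquad |b_n|\le\gamma_n*|v_n| .
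\end{equation}

Let $\mathcal L$ denote the Laplace transform, and put $H=1-\frac K2\mathcal L\hat g$. Since $\hat g>0$ and $\int_0^\infty\hat g=\pi g(0)>2/K$, the function $H$ has a zero $\lambda>0$. It is holomorphic and tends to $1$ at infinity in $\{\Re\zeta\ge\lambda/2\}$. So we can fix $\sigma\in(\lambda/2,\lambda)$ such that $\inf_{\Re\zeta=\sigma}|H(\zeta)|>0$. Let $\|v\|_\sigma=\|e^{-\sigma t}v\|_{L^2(0,\infty)}$. This is finite for each $v_n$, because $v_n$ is bounded. By dominated convergence $\mathcal L\gamma_n(\sigma)\to0$, and so $\|b_n\|_\sigma\le o(1)\|v_n\|_\sigma$. Plancherel's theorem and \eqref{volt} give
$$\|v_n\|_\sigma\le C+o(1)\|v_n\|_\sigma .$$
Hence $\|v_n\|_\sigma$ is bounded and $\|b_n\|_\sigma\to0$. Taking the Laplace transform of \eqref{volt} at $\lambda$, we obtain
$$0=H(\lambda)\mathcal Lv_n(\lambda)=\mathcal LF_n(\lambda)+\mathcal Lb_n(\lambda)\longrightarrow\tfrac12\mathcal L\hat g(\lambda)=\frac1K .$$
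This contradiction proves \eqref{claim} and the theorem.
\end{proof}

\section{Proof of Theorem \ref{main2}}

In this section we construct $S_q$, state the differential identity and the comparison principle, and combine them.

Let $\Pi=\{\Re p>0\}$ and write $p=y-i\omega$. Suppose that $h$ is holomorphic in $\Pi$ and has at most polynomial growth on each half-plane $\{y\ge y_0\}$, $y_0>0$. Define
\begin{equation}\label{bra}
\langle h\rangle_\tau=\sqrt{\tau/\pi}\int_\R e^{\tau p^2}h(p)\,d\omega,\qquad\tau>0 .
\end{equation}
By Cauchy's theorem, this does not depend on $y>0$. It is real-analytic in $\tau$, and it is real if $h$ is real on $(0,\infty)$. We say that $h$ is admissible with bound $A$ if $|h(p)|\le A|p|^2/y^2$ in $\Pi$. In that case the choice $y=\tau^{-1/2}$ gives
$$|\langle h\rangle_\tau|\le eA\int g_\tau(\omega)(1+\tau\omega^2)\,d\omega\le5A .$$
So we may define
$$\langle h\rangle=\int_0^\infty\langle h\rangle_\tau\,d\mu(\tau),\qquad |\langle h\rangle|\le5A .$$
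By dominated convergence, $\langle h_n\rangle\to\langle h\rangle$ if $h_n\to h$ pointwise and the $h_n$ are admissible with a common bound. If $h$ is bounded, we can let $y\to0$ in \eqref{bra} and get
\begin{equation}\label{bdry}
\langle h\rangle_\tau=\int g_\tau(\omega)h(-i\omega)\,d\omega .
\end{equation}
In particular, $R_q(t)=\langle z(t,\cdot)\rangle$.

Now let $q\in\Q$ be real. Our auxiliary function is the Weyl function of the potential $q^2$. That is, for $p\in\Pi$ and $t\in\R$ we set $m(t,p)=2\dot\psi(t)$, where
\begin{equation}\label{weyl}
4\ddot\psi=(p^2+q^2)\psi\ \text{ on }(-\infty,t),\qquad\psi\in H^1(-\infty,t),\qquad\psi(t)=1 .
\end{equation}
We also put
\begin{equation}\label{defs}
\kappa=p\,\frac{1+z^2}{1-z^2},\qquad\varrho=\frac{m-p}{m+p},\qquad\Lambda=\log(1-z^2)-2\log(1-\varrho).
\end{equation}
For $q\equiv a$ we have $m=\kappa=\sqrt{p^2+a^2}$ and $\varrho=z_a^2$.

\begin{Prop}\label{ident}
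Let $q\in\Q$ be real. Then $m$ is well defined and holomorphic in $p\in\Pi$, and $|\varrho|<1$. If $q_n\to q$ a.e., then $m_n(t,p)\to m(t,p)$. Moreover,
\begin{equation}\label{bounds}
\Big|\frac mp-1\Big|\le\frac{K^2}{y^2},\qquad\Big|\frac\kappa p-1\Big|\le\frac{K^2}{y^2},\qquad|\Lambda|\le\frac{CK}y .
\end{equation}
If $q$ is continuous, then
\begin{equation}\label{id}
q\dot z-p\dot\Lambda=\frac{q^2}2(\varrho-z^2)+p(m-\kappa).
\end{equation}
\end{Prop}

The two terms on the right of \eqref{id} have no sign at a fixed real frequency $\omega$. They acquire one after averaging against a Gaussian.

\begin{Prop}\label{comp}
Let $q\in\Q$ be real and $C^1$, with $\dot q$ bounded. Then, for every $t\in\R$ and $\tau>0$,
$$\langle p(m-\kappa)\rangle_\tau\ge0,\qquad\langle\varrho-z^2\rangle_\tau\ge0 .$$
The second inequality is strict unless $q$ is constant on $(-\infty,t]$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{main2}]
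By \eqref{bounds}, $p\Lambda$ is admissible with bound $CK$. We define
$$S_q(t)=\langle p\Lambda(t,\cdot)\rangle .$$
This number is real and depends only on the past of $q$ before time $t$. Property (a) follows from the continuity of $z$ and $m$ with respect to $q$.

\medskip
\noindent{\bf Step I: Constant fields.} For $q\equiv a$ we have $\Lambda=-\log(1-z_a^2)$ and $a(1-z_a^2)=2pz_a$. Hence $\partial_a(p\Lambda)=a\,\partial_az_a$, that is,
$$p\Lambda=az_a-\int_0^az_b\,db .$$
Applying $\langle\cdot\rangle$ gives (b).

\medskip
\noindent{\bf Step II: The dissipation inequality.} Let $q$ be as in (c). By \eqref{bounds} and \eqref{zdot} below, the functions $\dot z$, $\varrho-z^2$ and $p(m-\kappa)$ are admissible, with bounds independent of $t$. They are also continuous in $t$. By \eqref{id}, the same holds for $p\dot\Lambda$. So $S_q$ and $R_q$ are $C^1$, and
$$q\dot R_q-\dot S_q=\int_0^\infty\Big(\frac{q^2}2\langle\varrho-z^2\rangle_\tau+\langle p(m-\kappa)\rangle_\tau\Big)d\mu(\tau).$$
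By Proposition \ref{comp}, the integrand is nonnegative. It is positive for every $\tau$ if $q(t)\neq0$ and $q$ is not constant on $(-\infty,t]$. This proves (c).
\end{proof}

\section{A differential identity and proof of Proposition \ref{ident}}

\begin{proof}[Proof of Proposition \ref{ident}]
We proceed in three steps. All norms below are those of $L^2(-\infty,t)$.

\medskip
\noindent{\bf Step I: The auxiliary function.} The form $\bar p\int(4|\dot\psi|^2+(p^2+q^2)|\psi|^2)$ has real part
$$y\big(4\|\dot\psi\|^2+\|q\psi\|^2+|p|^2\|\psi\|^2\big),$$
so it is coercive on $H^1$. By the Lax--Milgram theorem, \eqref{weyl} has a unique solution. This solution is holomorphic in $p$, and for fixed $p$ it is bounded in $H^1$ uniformly in $q$ and $t$. It has no zeros: if $\psi(s)=0$, coercivity on $(-\infty,s)$ would give $\psi\equiv0$. Hence $m(s,p)=2\dot\psi(s)/\psi(s)$ for $s\le t$, and
\begin{equation}\label{mric}
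2\dot m=p^2+q^2-m^2 .
\end{equation}
Multiplying \eqref{weyl} by $\bar p\bar\psi$ and integrating, we get
\begin{equation}\label{energy}
\Re(\bar pm)=\frac y2\big(4\|\dot\psi\|^2+\|q\psi\|^2+|p|^2\|\psi\|^2\big)>0 .
\end{equation}
Thus $\Re(m/p)>0$, which means $|\varrho|<1$. For two fields $q_1,q_2$, Green's formula gives
\begin{equation}\label{green}
m_1(t)-m_2(t)=\frac12\int_{-\infty}^t(q_1^2-q_2^2)\psi_1\psi_2\,ds .
\end{equation}
Hence $|m_n-m|\le C\|(q_n^2-q^2)\psi\|\to0$ if $q_n\to q$ a.e.

\medskip
\noindent{\bf Step II: The bounds.} Take $q_2=0$ in \eqref{green}. Then $m_2=p$ and $\|\psi_2\|^2=1/y$, so $|m-p|^2\le\|q^2\psi\|^2/(4y)$. By \eqref{energy},
$$\|q^2\psi\|^2\le\min\big\{K^4\|\psi\|^2,\ K^2\|q\psi\|^2\big\}\le\frac{2K^2|m|}{y|p|}\min\{K^2,|p|^2\}.$$
Put $d=|m/p-1|$ and $b=K^2/y^2$. Since $|m|\le(1+d)|p|$ and $|p|\geq y$, we obtain
$$d^2\le\tfrac12\,b\,(1+d)\min\{b,1\}.$$
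If $d\le1$, this gives $d^2\le b^2$. If $d>1$, it gives $d^2\le bd$. In both cases $d\le b$. Next, by \eqref{rho} below,
$$\Big|\frac\kappa p-1\Big|\le\frac{2\rho^2}{1-\rho^2}=\frac{K\rho}y\le\frac{K^2}{2y^2}.$$
Finally,
$$\Lambda=2\log\frac{1+m/p}2-\log\frac{1+\kappa/p}2,$$
and both $m/p$ and $\kappa/p$ have positive real part. For $\Re\zeta\ge0$ we have $|\log\frac{1+\zeta}2|\le C|\zeta-1|^{1/2}$. This proves \eqref{bounds}.

\medskip
\noindent{\bf Step III: The identity.} Since $q$ is real, \eqref{ric} and \eqref{mric} give
$$\dot z=-pz+\frac q2(1-z^2),\qquad\dot\varrho=-p\varrho+\frac{q^2}{4p}(1-\varrho)^2 .$$
We have $\kappa-p=2pz^2/(1-z^2)$ and $m-p=2p\varrho/(1-\varrho)$. Therefore
\begin{align*}
\partial_t\log(1-z^2)&=(\kappa-p)-qz,\\
-2\,\partial_t\log(1-\varrho)&=-(m-p)+\frac{q^2}{2p}(1-\varrho).
\end{align*}
Adding and multiplying by $p$, we find
$$p\dot\Lambda=p(\kappa-m)-pqz+\frac{q^2}2(1-\varrho).$$
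Subtracting this from $q\dot z=-pqz+\frac{q^2}2(1-z^2)$ yields \eqref{id}.
\end{proof}

\section{A comparison principle and proof of Proposition \ref{comp}}

We first identify $\tilde h(\tau):=\langle h\rangle_\tau/\sqrt{\pi\tau}$ as an inverse Laplace transform in the variable $p^2$.

\begin{Lem}\label{inv}
Let $h$ be holomorphic in $\Pi$ and bounded on each half-plane $\{y\ge y_0\}$, $y_0>0$. Then, for real $p_0>0$,
$$\frac{h(p_0)}{p_0}=\int_0^\infty e^{-p_0^2\tau}\,\tilde h(\tau)\,d\tau,$$
and the integral converges absolutely.
\end{Lem}

\begin{proof}
Use \eqref{bra} with $0<y<p_0$. Since $\Re(p_0^2-p^2)=p_0^2-y^2+\omega^2$, Fubini's theorem applies, and the integral equals
$$\frac1\pi\int_\R\frac{h(p)}{p_0^2-p^2}\,d\omega .$$
Closing the contour to the right and taking the residue at $p_0$ gives $h(p_0)/p_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{comp}]
In Steps I, II and IV, $p$ is real with $p\ge p_1$, where $p_1\ge3K$ and $p_1^2\ge1+2\|\dot q\|_{L^\infty}$. Then $z$ is real and $|z|\le1/6$.

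\medskip
\noindent{\bf Step I: The Darboux pair.} Put
$$M=\frac{1-z}{1+z},\qquad m_+=q+pM,\qquad m_-=-q+\frac pM .$$
Equation \eqref{ric} becomes $\dot M=\frac p2(1-M^2)-qM$. A direct computation gives
\begin{equation}\label{pair}
2\dot m_\pm=p^2+q^2\pm2\dot q-m_\pm^2,\qquad\kappa=\frac{m_++m_-}2 .
\end{equation}
The functions $m_\pm$ are bounded in time, and $m_\pm\ge5p/7-K>0$. Fix $t$ and set
$$\psi_\pm(s)=\exp\Big(-\frac12\int_s^tm_\pm\Big),\qquad s\le t .$$
These are bounded $C^2$ solutions of $4\ddot\psi_\pm=(p^2+q^2\pm2\dot q)\psi_\pm$, with $\psi_\pm(t)=1$ and $2\dot\psi_\pm(t)=m_\pm(t)$.

\medskip
\noindent{\bf Step II: Comparison.} Let $B$ be a standard Brownian motion. For $\ell>0$ put $X_u=t-\ell+\sqrt8B_u$, and let $\sigma$ be the first time at which $X$ hits $t$. The potentials $p^2+q^2$ and $p^2+q^2\pm2\dot q$ are positive and continuous. So the Feynman--Kac formula applies to $\psi_\pm$ and to the solution $\psi$ of \eqref{weyl}. It gives
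\begin{align*}
&\frac{\psi_+(t-\ell)+\psi_-(t-\ell)}2-\psi(t-\ell)\\
&\qquad=\mathbb E\Big[e^{-p^2\sigma}\,e^{-\int_0^\sigma q(X_u)^2du}\Big(\cosh\Big(2\int_0^\sigma\dot q(X_u)\,du\Big)-1\Big)\Big].
\end{align*}
As a function of $p^2\ge p_1^2$, the right side is the Laplace transform of a nonnegative measure. Divide by $\ell$ and let $\ell\to0$. By \eqref{pair}, the left side tends to $\frac12(m-\kappa)(t,p)$. A finite pointwise limit, on a half-line, of Laplace transforms of nonnegative measures is again such a transform \cite[Section XIII.1, Theorem 2a]{Fe}. Hence there is a nonnegative measure $\nu$ on $[0,\infty)$ such that
\begin{equation}\label{nu}
(m-\kappa)(t,p)=\int_{[0,\infty)}e^{-p^2\tau}\,d\nu(\tau),\qquad p>p_1 .
\end{equation}

\medskip
\noindent{\bf Step III: The two inequalities.} For $p\in\Pi$ and $\varepsilon>0$, put
$$h=p(m-\kappa),\qquad h_\varepsilon=\frac h{(1+\varepsilon p^2)^2}.$$
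We have $|h|\le2K^2|p|^2/y^2$ by \eqref{bounds}, and
$$|1+\varepsilon p^2|=\varepsilon\,|p-i\varepsilon^{-1/2}|\,|p+i\varepsilon^{-1/2}|\ge\varepsilon y|p| .$$
So Lemma \ref{inv} applies to $h_\varepsilon$. By \eqref{nu}, $h_\varepsilon/p$ is also the Laplace transform of the convolution of $\nu$ with $\varepsilon^{-2}\tau e^{-\tau/\varepsilon}$. Uniqueness of the Laplace transform gives $\langle h_\varepsilon\rangle_\tau\ge0$ for all $\tau>0$. Moreover,
$$|1+\varepsilon p^2|\ge|p|\Re(1/p+\varepsilon p)\ge y/|p| .$$
Thus we may let $\varepsilon\to0$ in \eqref{bra} by dominated convergence, and obtain $\langle p(m-\kappa)\rangle_\tau\ge0$.

Next put $h_1=1-z^2$, $h_2=1-\varrho$ and $h_3=\varrho-z^2$. These functions are bounded in $\Pi$. By \eqref{defs},
\begin{equation}\label{prod}
\frac{h_3}p=\frac12\cdot\frac{h_1}p\cdot\frac{h_2}p\cdot(m-\kappa).
\end{equation}
For $j=1,2$, the function $\Re h_j$ is bounded, harmonic and positive in $\Pi$. Its boundary values are therefore nonnegative and not a.e. zero. By \eqref{bdry}, $\tilde h_j(\tau)>0$ for every $\tau>0$. Lemma \ref{inv}, \eqref{nu} and \eqref{prod} now give
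\begin{equation}\label{conv}
\tilde h_3=\tfrac12\,\tilde h_1*\tilde h_2*\nu\quad\text{a.e. on }(0,\infty).
\end{equation}
Since $\tilde h_3$ is continuous, $\langle\varrho-z^2\rangle_\tau\ge0$ for all $\tau>0$.

\medskip
\noindent{\bf Step IV: The case of equality.} Suppose that $\tilde h_3(\tau_0)=0$ for some $\tau_0>0$. The function $\tilde h_1*\tilde h_2$ has a positive lower bound on each compact subset of $(0,\infty)$. So \eqref{conv} and the continuity of $\tilde h_3$ force $\nu([0,\tau_0/2])=0$. Then $\tilde h_3=0$ on $(0,\tau_0/2)$, and by analyticity $\tilde h_3\equiv0$. By Lemma \ref{inv} and \eqref{prod}, $m(t,p)=\kappa(t,p)$ for all real $p>0$.

Fix $p\ge p_1$ and put $\eta=(m_+-m_-)/2$. By \eqref{mric} and \eqref{pair},
$$2\,\partial_t(m-\kappa)=-(m+\kappa)(m-\kappa)+\eta^2,\qquad\dot\eta=\dot q-\kappa\eta .$$
The function $m-\kappa$ is bounded in time, and $m+\kappa\ge p$. Hence
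$$0=(m-\kappa)(t)=\frac12\int_{-\infty}^t\exp\Big(-\frac12\int_s^t(m+\kappa)\Big)\eta(s)^2\,ds .$$
So $\eta=0$ on $(-\infty,t]$, and therefore $\dot q=0$ there.
\end{proof}

\section{Appendix: The driven flow and the Cauchy problem}

In this section we prove the properties of \eqref{ric} and \eqref{kur} that were used above. The field $q\in\Q$ may be complex. Related statements on the attraction to the Ott--Antonsen manifold can be found in \cite{OA09,DF}.

\begin{Prop}\label{flow}
Let $q\in\Q$ and $p=y-i\omega\in\Pi$. Equation \eqref{ric} has exactly one solution on $\R$ with $\sup_t|z|<1$. It is holomorphic in $p$, depends only on the past of $q$, and satisfies
\begin{equation}\label{rho}
|z|\le\rho:=\frac K{y+\sqrt{y^2+K^2}},\qquad\text{where}\quad K(1-\rho^2)=2y\rho .
\end{equation}
If $q_n\to q$ a.e., then $z_n(t,p)\to z(t,p)$ and $R_{q_n}(t)\to R_q(t)$. The function $R_q$ is Lipschitz with constant $10K$. It is $C^1$ if $q$ is continuous, and real if $q$ is real.
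\end{Prop}

\begin{proof}
Every solution of \eqref{ric} satisfies
$$\frac d{dt}|z|^2=-2y|z|^2+\Re(\bar qz)(1-|z|^2).$$
So the open and the closed unit discs are forward invariant for $y\ge0$, and the disc $|z|\le\rho$ is forward invariant for $y>0$. For two different solutions in the open unit disc, we have
$$\frac d{dt}\log|z_1-z_2|^2=-2y-\Re\big(\bar q(z_1+z_2)\big).$$
Combining the two formulas gives
\begin{equation}\label{contr}
\frac d{dt}\log\frac{|z_1-z_2|^2}{(1-|z_1|^2)(1-|z_2|^2)}=-2y-\sum_{j=1}^2\frac{2y|z_j|^2}{1-|z_j|^2}\le-2y .
\end{equation}
This proves uniqueness. It also shows that $\Phi_{s,t}(0;p)$ has a limit $z(t,p)$ as $s\to-\infty$, with
$$|z(t,p)-\Phi_{s,t}(0;p)|\le(1-\rho^2)^{-1/2}e^{-y(t-s)}.$$
Holomorphy in $p$ and continuity in $q$ hold for $\Phi_{s,t}(0;p)$, and they pass to the limit by this estimate. Finally, $\rho\le K/2y$, so \eqref{ric} gives
\begin{equation}\label{zdot}
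|\dot z|\le2K|p|/y .
\end{equation}
Thus $\dot z$ is admissible with bound $2K$, and the assertions about $R_q=\langle z\rangle$ follow.
\end{proof}

\begin{Prop}\label{memory}
Let $F\in L^1(\T\times\R)$ and let $l\ge1$ be an integer. Then, as $t\to\infty$,
$$\sup_{q\in\Q}\Big|\iint F(\theta,\omega)\big[\Phi_{0,t}(e^{i\theta};-i\omega)^l-\Phi_{0,t}(0;-i\omega)^l\big]\,d\theta\,d\omega\Big|\longrightarrow0 .$$
\end{Prop}

\begin{proof}
The bracket has modulus at most $2$. So it suffices to treat the functions $F=e^{-ik\theta}e^{-(\omega-b)^2}$ with $k\in\mathbb Z$ and $b\in\R$, whose span is dense in $L^1$ by Wiener's theorem. The function $\Phi_{0,t}(\zeta;p)^l-\Phi_{0,t}(0;p)^l$ is holomorphic for $|\zeta|<1$, $p\in\Pi$, and it is bounded and continuous up to the boundary. Let $c_k(p)$ be its $k$-th Taylor coefficient in $\zeta$, with $c_k=0$ for $k\le0$. Applying \eqref{contr} with the initial points $0$ and $\zeta$, $|\zeta|=1/2$, we get $|c_k(p)|\le2^kl\,e^{-yt}$. The integral to be estimated equals
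$$2\pi\int_\R e^{-(\omega-b)^2}c_k(-i\omega)\,d\omega .$$
Moving the contour to $\Im\omega=1$ shows that it is $O(e^{-t})$, uniformly in $q$.
\end{proof}

\begin{Prop}\label{homeo}
For each $T\in\R$, the maps $\fin\mapsto r\in C([-|T|,|T|])$ and $\fin\mapsto f(T)\in\X$ are continuous on $\X$.
\end{Prop}

\begin{proof}
Let $\Theta_t$ and $\tilde\Theta_t$ be the characteristic flows of two solutions, and put $d(t)=\sup_{\theta,\omega}|\Theta_t-\tilde\Theta_t|$. Then
$$|r-\tilde r|(t)\le\|\fin-\tilde f_{\rm in}\|_{L^1}+d(t),\qquad d(t)\le K\Big|\int_0^t\big(|r-\tilde r|+d\big)ds\Big| .$$
Gronwall's inequality gives the first assertion. It also shows that, as $\tilde f_{\rm in}\to\fin$, the flows converge uniformly, together with their derivatives $\partial_\theta\Theta_t=\exp(-K\int_0^tr\cos\Theta_s\,ds)$. Transport by each flow is an isometry of $L^1$. So the second assertion follows by approximating $\fin$ in $L^1$ by continuous functions with compact support.
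\end{proof}

\end{document}
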